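\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\ue}{\mathbf u}
\newcommand{\ve}{\mathbf v}
\newcommand{\ee}{\mathbf e}
\newcommand{\X}{\mathbf X}
\newcommand{\G}{\mathbf G}
\newcommand{\Rey}{\mathrm{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{On the drag of a body of revolution in a steady Navier--Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the steady Navier--Stokes flow past a body of revolution at an arbitrary Reynolds number $\Rey$. For every axially symmetric solution with finite Dirichlet integral, we prove that the drag is at least $c\,\Rey^{1/34}$ times the Stokes drag of a ball inscribed in the body and centred on the axis. The constant $c>0$ is absolute. Hence the classical lower bound by the Stokes drag is not of the right order at large Reynolds numbers, whatever the shape of the body.
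\end{abstract}

\section{Introduction}

Let $\Omega=\R^3\setminus K$ be an exterior domain, the body $K$ being the closure of a bounded open set with $C^\infty$-smooth boundary. The steady flow of a viscous fluid of unit density past $K$ is described by the problem
\begin{equation}\label{NS}
\left\{
\begin{aligned}
-\nu\Delta\ue+(\ue\cdot\nabla)\ue+\nabla p&=0 &&\text{in }\Omega,\\
\dv\ue&=0 &&\text{in }\Omega,\\
\ue&=0 &&\text{on }\partial\Omega,\\
\ue(x)&\to U\ee_z &&\text{as }|x|\to\infty,
\end{aligned}
\right.
\end{equation}
where $\nu>0$ is the viscosity, $U>0$ is the speed of the stream and $\ee_z=(0,0,1)$. A smooth solution whose Dirichlet integral
\[
D=\int_\Omega|\nabla\ue|^2\,dx
\]
is finite is called a \emph{$D$-solution}. Its \emph{drag} is the number
\[
\F=\int_{\partial K}\ee_z\cdot\bigl(-p\,\mathbf n+\nu(\nabla\ue+\nabla\ue^{T})\mathbf n\bigr)\,dS,
\]
where the unit normal $\mathbf n$ points into the fluid.

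In 1933 Leray \cite{Leray} constructed a $D$-solution for all values of $\nu$ and $U$. By the work of Finn \cite{Finn} and Babenko \cite{Babenko}, every $D$-solution satisfies the energy equality
\begin{equation}\label{energy}
U\F=\nu D.
\end{equation}
Among all solenoidal fields with the same boundary values, the Stokes flow has the least Dirichlet integral. Therefore the drag is never smaller than the Stokes drag (see Keller, Rubenfeld and Molyneux \cite{KRM}). In particular, if $K$ contains a ball of radius $a$, then
\begin{equation}\label{stokes}
\F\ge 6\pi\nu aU.
\end{equation}
For a ball this bound is sharp as the Reynolds number $\Rey=aU/\nu$ tends to zero.

For large $\Rey$ one expects \eqref{stokes} to be far from the truth, since a boundary layer of Prandtl's type would contribute a drag of order $\nu aU\,\Rey^{1/2}$. Nevertheless, as far as we know, it has remained open whether the ratio $\F/(\nu aU)$ must tend to infinity, even for a ball and for axially symmetric flows. The rigorous estimates known to us at large Reynolds numbers are upper bounds \cite{KG,Tilgner,VY}.

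The answer is not obvious, because the flow may screen the body from the stream by large eddies. In the computations of Fornberg \cite{Fornberg}, the wake of a ball comes to resemble Hill's spherical vortex. For plane flow past a cylinder, the formal asymptotic theory of Chernyshenko \cite{Chern} predicts that the screening is so effective that the drag per unit length stays of order $\nu U$ as $\Rey\to\infty$. The no-slip condition also has to play a role, since Levich's drag $12\pi\nu aU$ for a spherical bubble \cite{Levich} is again of Stokes order.

Here we answer the question for axially symmetric flows. Let $(r,\theta,z)$ be the cylindrical coordinates and write $\ue=u_r\ee_r+u_\theta\ee_\theta+u_z\ee_z$. A solution is \emph{axially symmetric} if $u_r,u_\theta,u_z$ and $p$ do not depend on $\theta$. Our assumption on the body is the following.
\begin{enumerate}
\item[$(H)$] $K$ is invariant under rotations about the $z$-axis, each connected component of $K$ meets the axis, and $K$ contains a ball of radius $a$ centred on the axis.
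\end{enumerate}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. If $K$ satisfies $(H)$, then for all $\nu,U>0$ every axially symmetric $D$-solution of \eqref{NS} satisfies
\begin{equation}\label{bound}
\F\ge c\,\nu aU\Bigl(\frac{aU}{\nu}\Bigr)^{1/34}.
\end{equation}
\end{theorem}

Since $c$ does not depend on $K$, streamlining the body cannot bring the drag back to the Stokes order. The same is true for convex bodies of prescribed volume, a constraint familiar from the minimum drag problem \cite{Pironneau}.

\begin{corollary}\label{convex}
Let $K$ be a smooth convex body of revolution of volume $b^3$. Then every axially symmetric $D$-solution of \eqref{NS} satisfies
\[
\F\ge c\,\nu bU\Bigl(\frac{bU}{\nu}\Bigr)^{1/104}
\]
with an absolute constant $c>0$.
\end{corollary}

\begin{remark}
Axially symmetric $D$-solutions exist for all $\nu$ and $U$, since Leray's construction can be carried out in the symmetric class (see also \cite{KPR18}). Theorem~\ref{main} applies to all of them. Nothing is assumed about the size of the velocity, the streamline pattern or the existence of an inviscid limit. We do not expect the exponent $1/34$ to be optimal, and the question remains open for solutions without symmetry.
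\end{remark}

Our proof plays two facts against each other. Let $\psi$ be the Stokes stream function and let $\zeta=r^{-1}\ee_\theta\cdot\curl\ue$ be the reduced vorticity. The first fact is kinematic. If the origin lies inside the body, then the no-slip condition gives
\begin{equation}\label{idintro}
\int_\Omega\zeta\,\dv\Bigl(\frac{\psi\,x}{|x|^7}\Bigr)\,dx=-7\int_\Omega\frac{(x\cdot\nabla\psi-4\psi)^2}{r^2|x|^9}\,dx.
\end{equation}
This is an identity of Rellich--Pohozaev type, and the multiplier is the one behind the monotonicity formula of Weiss \cite{Weiss} for the obstacle problem. The right-hand side measures how far $\psi$ is from being homogeneous of degree four. It cannot vanish, because the stream function of the uniform flow has degree two. In three dimensions the flow is close to uniform at distances much larger than $D$ (in units with $a=U=1$), and so the right-hand side is at least $cD^{-4}$ in absolute value.

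The second fact is dynamic. The left-hand side of \eqref{idintro} would vanish if $\zeta$ were constant on each connected component of the set $\{\psi\ne0\}$. This is what the Prandtl--Batchelor theory \cite{Batchelor} predicts in the limit $\nu\to0$. For plane flows, a rigorous form of that theory without assumptions on the streamlines was recently obtained by Gui, Xie and Xu \cite{GXX}. We need an estimate at positive viscosity whose constants depend only on $D$. We obtain it by integrating the vorticity equation over a region cut out by two curves, along which $\zeta$ stays below and above given levels. The use of such curves goes back to Amick \cite{Amick}. Flux estimates across level sets in the meridian plane were developed, for the total head pressure, by Korobkov, Pileckas and Russo \cite{KPR15}.

In Section~2 we recall the behaviour of $D$-solutions at infinity and collect elementary properties of $\psi$ and $\zeta$. In Section~3 we assume that $D$ is too small, establish the two facts above, and show that they are incompatible.

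\section{Preliminaries}

We write $\rho=|x|$, and $\|\cdot\|_q$ denotes the norm in $L^q$ with respect to the three-dimensional Lebesgue measure. The letters $C$ and $c$ stand for positive absolute constants. Constants which may depend on the solution are denoted by $C_\ue$. They are used only to justify integrations by parts and the maximum principle.

Let $\DD$ be the meridian section of $\Omega$ in the half-plane $\{(r,z):r>0\}$. Its boundary is piecewise smooth, with right angles where $\partial K$ meets the axis. By $(H)$ the complement of $\DD$ in the extended plane is connected, so $\DD$ is a simply connected domain. We identify a subset of $\DD$ with the solid which it generates by rotation, so that $dx=2\pi r\,dr\,dz$.

\subsection{Behaviour at infinity}

The following facts are classical; see \cite{Finn,Babenko} and \cite[Theorem~X.5.1 and Sections~X.7, X.8]{Galdi}.

\begin{lemma}\label{classical}
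Let $(\ue,p)$ be a $D$-solution of \eqref{NS} with $U>0$. Then $\ue,p\in C^\infty(\overline\Omega)$, every derivative of $\ue$ tends to zero at infinity, the equality \eqref{energy} holds, and for large $\rho$
\begin{equation}\label{decay}
|\ue-U\ee_z|\le C_\ue\Bigl(\frac1{\rho\,(1+\rho-z)}+\frac1{\rho^{5/4}}\Bigr).
\end{equation}
\end{lemma}

From now on $(\ue,p)$ is an axially symmetric $D$-solution.

\begin{lemma}
The solution has no swirl, that is, $u_\theta\equiv0$.
\end{lemma}

\begin{proof}
The function $\Gamma=ru_\theta$ satisfies $\nu(\Delta-\frac2r\partial_r)\Gamma=\ue\cdot\nabla\Gamma$ in $\DD$ and vanishes on $\partial\DD$. Since $r^2\le2\rho(\rho-z)$, the estimate \eqref{decay} shows that $\Gamma\to0$ at infinity. The maximum principle gives $\Gamma\equiv0$.
\end{proof}

After a translation along the axis and a rescaling, we may assume that
\[
U=1,\qquad a=1,\qquad \{\rho\le1\}\subset K.
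\]
Then $\nu=1/\Rey$, and by \eqref{energy} the estimate \eqref{bound} takes the form
\begin{equation}\label{goal}
\nu D^{34}\ge c.
\end{equation}

\subsection{The stream function}

Extend $\ue$ by zero to $K$ and put $\ve=\ue-\ee_z$. Then $\ve$ is a Lipschitz solenoidal field in $\R^3$, it tends to zero at infinity, and $\|\nabla\ve\|_2^2=D$. The Sobolev inequality gives $\|\ve\|_6\le CD^{1/2}$. Hence for every plane $\Pi\subset\R^3$
\begin{equation}\label{trace}
\int_\Pi|\ve|^4\,dS\le4\int_{\R^3}|\ve|^3|\nabla\ve|\,dx\le CD^2.
\end{equation}
Since $|\ve|=1$ in the unit ball, the Hardy inequality $\|\ve/\rho\|_2^2\le4D$ yields $D\ge\pi$. In particular, $\log D\ge1$.

The stream function is defined by
\[
\psi(r,z)=\int_0^r u_z(t,z)\,t\,dt .
\]
It satisfies $\partial_r\psi=ru_z$ and $\partial_z\psi=-ru_r$, whence $|\nabla\psi|=r|\ue|$ and $\ue\cdot\nabla\psi=0$. It vanishes on the axis and is constant on each component of $K$. So, by $(H)$,
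\begin{equation}\label{cauchy}
\psi=0,\qquad\nabla\psi=0\qquad\text{in }K\text{ and on }\partial\DD.
\end{equation}
We measure the deviation from the uniform stream by the function
\[
W=|\ve|+\Bigl|\frac{\psi}{r^2}-\frac12\Bigr|.
\]

\begin{lemma}\label{stream}
The following estimates hold:
\begin{gather}
\|W\|_6\le CD^{1/2},\qquad |\nabla\psi|+\frac{|\psi|}{r}\le2r(1+W),\label{W}\\
\Bigl|\psi-\frac{r^2}2\Bigr|\le CD^{1/2}r^{3/2}.\label{point}
\end{gather}
In particular, $r\le CD$ at every point where $|\psi|\le2$.
\end{lemma}

\begin{proof}
We have
\[
\frac{\psi}{r^2}-\frac12=\int_0^1v_z(\tau x_1,\tau x_2,z)\,\tau\,d\tau,
\]
and the $L^6$ norm of $v_z(\tau x_1,\tau x_2,z)$ equals $\tau^{-1/3}\|v_z\|_6$. The first inequality in \eqref{W} follows from the Minkowski inequality, and the second from the definition of $W$. Next, $2\pi(\psi-r^2/2)$ is the integral of $v_z$ over a horizontal disk of radius $r$, so \eqref{trace} and the H\"older inequality give \eqref{point}. The last assertion follows from \eqref{point}.
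\end{proof}

\subsection{The maximum principle for the vorticity}

In the absence of swirl $\curl\ue=\omega\,\ee_\theta$, and $\|\omega\|_2^2\le2D$. The reduced vorticity $\zeta=\omega/r$ is smooth in $\overline\Omega$, and by Lemma~\ref{classical} it tends to zero at infinity. In $\DD$ we have
\begin{gather}
\Delta\psi-\frac2r\,\partial_r\psi=-r^2\zeta,\label{psieq}\\
\nu\Bigl(\Delta\zeta+\frac2r\,\partial_r\zeta\Bigr)=\ue\cdot\nabla\zeta,\label{zetaeq}
\end{gather}
where $\Delta$ is the three-dimensional Laplacian.

\begin{lemma}\label{arcs}
Let $\xi=\zeta$ or $\xi=-\zeta$, let $k>0$, and let $O$ be one of the two subsets $\{\xi>k\}$ and $\{\xi<k\}$ of $\overline\DD$. Then every point of $O\cap\DD$ can be joined to $\partial\DD$ by a simple polygonal arc which lies in $O$ and, except for its last point, in $\DD$.
\end{lemma}

\begin{proof}
Let $O_0$ be the component of $O\cap\DD$ which contains the given point. Since $\partial\DD$ is piecewise smooth, it suffices to find a point of $\overline{O_0}\cap\partial\DD$ that belongs to $O$.

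Suppose that $O_0$ is unbounded. As $\xi\to0$ at infinity, we must have $O=\{\xi<k\}$, and $O_0$ contains the connected set $\DD\cap\{\rho>R\}$ for large $R$. Any distant point of the axis will do.

Suppose that $O_0$ is bounded. Then $\partial O_0\cap\DD$ is not empty and $\xi=k$ on it, so $\xi$ is not constant in $O_0$. By the strong maximum principle for \eqref{zetaeq}, the maximum of $|\xi-k|$ over $\overline{O_0}$ is attained on $\partial\DD$. The point where it is attained belongs to $O$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Contradiction argument}

Let $\eta\in(0,1)$ be a small absolute constant, to be fixed at the end of the proof. Contrary to \eqref{goal}, assume that
\begin{equation}\label{contra}
\nu D^{34}\le\eta^4.
\end{equation}
We are going to split the flow at the level $|\psi|=s$, where
\[
s=\eta\,D^{-48/5}.
\]
By \eqref{contra}, $\nu D^5s^{-3}\le\eta D^{-1/5}$. Using also $\log D\le5D^{1/5}$ and $\eta\log(1/\eta)\le1$, we obtain
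\begin{equation}\label{param}
s\le D^{-2},\qquad \nu D^5\le s^3,\qquad \frac{\nu D^5}{s^3}\log D\le5\eta,\qquad D^{19}s^2\log\frac Ds\le54\eta.
\end{equation}

Define
\[
\X=\frac{x}{\rho^7},\qquad h=\frac{x\cdot\nabla\psi-4\psi}{r},\qquad I=\int_\Omega\frac{h^2}{\rho^9}\,dx.
\]
Since $\dv\X=-4\rho^{-7}$, we have
\begin{equation}\label{divpsi}
\dv(\psi\X)=\rho^{-7}rh.
\end{equation}
The velocity is bounded, so
\begin{equation}\label{crude}
|\psi|\le C_\ue r^2,\qquad|\nabla\psi|\le C_\ue r,\qquad|h|\le C_\ue\rho,
\end{equation}
and $I$ is finite. Our aim is to show that $I>0$ and that \eqref{param} implies $I\le C\eta^{1/4}I$.

\subsection{An identity for the stream function}

The three lemmas of this subsection do not use the vorticity equation \eqref{zetaeq}.

\begin{lemma}\label{identity}
We have $\displaystyle\int_\Omega\zeta\,\dv(\psi\X)\,dx=-7I$.
\end{lemma}

\begin{proof}
In this proof $x=(r,z)$, and $\dv_2$ denotes the divergence in the plane of these two variables. Equation \eqref{psieq} reads $\dv_2(r^{-1}\nabla\psi)=-\omega$. The definition of $h$ gives
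\[
\nabla(rh)\cdot\nabla\psi=\tfrac12\,x\cdot\nabla|\nabla\psi|^2-3|\nabla\psi|^2.
\]
By homogeneity, $\dv_2(r^{-1}\rho^{-7}x)=-6r^{-1}\rho^{-7}$ and $\dv_2(r^{-1}\rho^{-9}x)=-8r^{-1}\rho^{-9}$. Consequently,
\begin{align*}
\dv_2\Bigl(-\frac{h\nabla\psi}{\rho^7}\Bigr)&=\frac{r\omega h}{\rho^7}-\frac{\nabla(rh)\cdot\nabla\psi}{r\rho^7}+\frac{7h(rh+4\psi)}{\rho^9},\\
\dv_2\Bigl(\frac{|\nabla\psi|^2x}{2r\rho^7}\Bigr)&=\frac{\nabla(rh)\cdot\nabla\psi}{r\rho^7},\\
\dv_2\Bigl(-\frac{14\psi^2x}{r\rho^9}\Bigr)&=-\frac{28\psi h}{\rho^9}.
\end{align*}
Let $\mathbf Y$ be the sum of the three fields on the left. Then
\[
\dv_2\mathbf Y=r\Bigl(\frac{\omega h}{\rho^7}+\frac{7h^2}{\rho^9}\Bigr).
\]
By \eqref{cauchy}, $\mathbf Y=0$ on $\partial K$, and by \eqref{crude}, $|\mathbf Y|\le C_\ue r\rho^{-6}$. We integrate over $\DD\cap\{r>\varepsilon,\ \rho<R\}$ and let $\varepsilon\to0$, $R\to\infty$. The boundary terms disappear, and the result is $\int_\Omega\rho^{-7}\omega h\,dx=-7I$. In view of \eqref{divpsi}, this is the assertion.
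\end{proof}

\begin{lemma}\label{lower}
The quantity $I$ satisfies
\begin{equation}\label{Ilow}
I\ge cD^{-4},\qquad\int_\Omega|\dv(\psi\X)|\,dx\le C(I\log D)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
In all of $\R^3$ we have
\[
h=-r+rv_z-zv_r-4r\Bigl(\frac\psi{r^2}-\frac12\Bigr),\qquad\text{so that}\qquad|h+r|\le4\rho W.
\]
Recall also that $h=0$ in $K$. For $R\ge1$, the H\"older inequality and \eqref{W} give
\[
I^{1/2}\ge\|\rho^{-9/2}r\|_{L^2(\rho>R)}-4\|\rho^{-7/2}W\|_{L^2(\rho>R)}\ge\Bigl(\frac{2\pi}3\Bigr)^{1/2}R^{-2}-CD^{1/2}R^{-5/2}.
\]
Take $R=C_1D$ with a sufficiently large absolute constant $C_1$. Then $I^{1/2}\ge R^{-2}$, which is the first inequality in \eqref{Ilow}.

With the same $R$, we deduce from \eqref{divpsi} that
\[
\int_{\Omega\cap\{\rho>R\}}|\dv(\psi\X)|\,dx\le\int_{\rho>R}\frac{1+4W}{\rho^5}\,dx\le CR^{-2}+CD^{1/2}R^{-5/2}\le CI^{1/2}.
\]
On the remaining part of $\Omega$, the Cauchy--Schwarz inequality gives
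\[
\int_{\Omega\cap\{\rho<R\}}|\dv(\psi\X)|\,dx\le I^{1/2}\Bigl(\int_{1<\rho<R}\frac{dx}{\rho^3}\Bigr)^{1/2}\le C(I\log D)^{1/2}.\qedhere
\]
\end{proof}

Next we show that the region $\{|\psi|<s\}$, which may contain boundary layers and vortex sheets, contributes little to the identity. Let
\[
T=\max\{-s,\min\{\psi,s\}\}.
\]

\begin{lemma}\label{band}
For $0<s\le1$,
\[
\int_\Omega|\zeta\,\dv(T\X)|\,dx\le CD^{3/4}s^{1/2}\Bigl(\log\frac Ds\Bigr)^{1/4}.
\]
\end{lemma}

\begin{proof}
Put
\[
N^2=\int_\Omega\frac{T^2}{r^2\rho^6}\,dx,\qquad B=\int_{\Omega\cap\{|\psi|<s\}}\frac{|\ue|^2}{\rho^{12}}\,dx.
\]
Recall that $\rho\ge1$ in $\Omega$. Hence, for fixed $r$, the integral of $\rho^{-6}$ over $\{z:(r,z)\in\DD\}$ is at most $C\min\{1,r^{-5}\}$. For $r\le1$ we have $|\psi|\le CD^{1/2}r$ by \eqref{point}. Therefore
\begin{equation}\label{N}
N^2\le C\int_0^1\min\{s^2,Dr^2\}\,\frac{dr}r+Cs^2\le Cs^2\log\frac Ds.
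\end{equation}
In particular, $N\le CD^{1/2}$.

By \eqref{psieq}, $\zeta=-\dv(r^{-2}\nabla\psi)$ away from the axis. We multiply this equation by $\rho^{-12}T$ and integrate by parts. There are no boundary terms, because of \eqref{cauchy} and \eqref{crude}, and we get
\[
B=\int_\Omega\frac{\zeta T}{\rho^{12}}\,dx+12\int_\Omega\frac{T\,x\cdot\nabla\psi}{r^2\rho^{14}}\,dx\le N\bigl(\|\omega\|_2+12\|\rho^{-10}\ue\|_{L^2(\Omega)}\bigr)\le CND^{1/2}.
\]
Finally, $\dv(T\X)=\mathbf 1_{\{|\psi|<s\}}\X\cdot\nabla\psi-4\rho^{-7}T$ almost everywhere. Hence
\[
\int_\Omega|\zeta\,\dv(T\X)|\,dx\le\|\omega\|_2\,(B^{1/2}+4N)\le CD^{3/4}N^{1/2},
\]
and it remains to insert \eqref{N}.
\end{proof}

\subsection{Level sets of the vorticity}

We come to the key estimate. It holds both in the eddies and in the outer stream.

\begin{lemma}\label{PB}
Let $0<s\le1$ and $\nu D^5\le s^3$. Then for every connected component $A$ of the open set $\{|\psi|>s\}\subset\DD$,
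\[
\osc_A\zeta\le C\Bigl(\frac{\nu D}{s^3}\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\osc_A\zeta=6\delta$ and assume that $\delta>0$. The set $\zeta(A)$ is an interval, and at least half of it lies on one side of zero. So, for $\xi=\zeta$ or $\xi=-\zeta$, there are a number $k\ge\delta$ and points $y_1,y_2\in A$ such that
\[
\xi(y_1)<k,\qquad\xi(y_2)>k+\delta.
\]
The function $\xi$ solves \eqref{zetaeq}, and the set $\{\xi\ge k\}$ is bounded. We introduce the sets
\[
S_0=\{s/2<|\psi|<s,\ k<\xi<k+\delta\}\ \subset\ S=\{|\psi|<2s,\ \xi>k\}
\]
and the quantity
\[
J=\int_S\xi\,r^2(1+W)^2\,dx.
\]

\smallskip\noindent
\emph{Step 1: a cross-cut of $\DD$.} By Lemma~\ref{arcs}, we can join $y_1$ to $\partial\DD$ by a simple polygonal arc $L_1\subset\{\xi<k\}$, and $y_2$ to $\partial\DD$ by a simple polygonal arc $L_2\subset\{\xi>k+\delta\}$. These two arcs are disjoint. Join $y_1$ to $y_2$ by a simple polygonal arc $L_0\subset A$. Keep only the part of $L_0$ between its last point on $L_1$ and the first subsequent point on $L_2$, and shorten $L_1$ and $L_2$ accordingly.

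Then $L=L_1\cup L_0\cup L_2$ is a simple arc which lies in $\DD$, except for its two endpoints on $\partial\DD$. Since $\DD$ is simply connected, $L$ divides it into two domains. Let $\DD'$ be one of them.

\smallskip\noindent
\emph{Step 2: the flux across $L$.} Choose a smooth even function $f$, supported in $\{s/2<|t|<s\}$, such that
\[
0\le f\le1,\qquad|f'|\le C/s,\qquad\int_0^sf(t)\,dt\ge s/4.
\]
Choose also a smooth function $\beta$ which equals $0$ on $(-\infty,k]$ and $1$ on $[k+\delta,\infty)$, with $|\beta'|\le C/\delta$ and $|\beta''|\le C/\delta^2$. The field
\[
\G=f(\psi)\bigl(\beta(\xi)\,\ue-\nu\nabla\beta(\xi)\bigr)
\]
has compact support in $\DD$, because $\psi=0$ on $\partial\DD$ and $\{\xi\ge k\}$ is bounded.

On $L_1$ and on $L_0$ we have $\G=0$. On $L_2$ we have $\G=f(\psi)\ue$, and $\psi$ runs along $L_2$ from $0$ to a value with $|\psi|>s$. Hence the absolute value of the flux of $\G$ through the surface generated by $L$ is
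\[
2\pi\Bigl|\int_{L_2}f(\psi)\,d\psi\Bigr|=2\pi\int_0^sf(t)\,dt\ge\frac{\pi s}2.
\]
On the other hand, \eqref{zetaeq} and the identity $\ue\cdot\nabla\psi=0$ give
\[
\dv\G=\nu\Bigl(\frac2r\,f(\psi)\beta'(\xi)\,\partial_r\xi-f(\psi)\beta''(\xi)|\nabla\xi|^2-f'(\psi)\beta'(\xi)\,\nabla\psi\cdot\nabla\xi\Bigr).
\]
This expression vanishes outside $S_0$. In $S_0$ we have $1/r\le2|\psi|/(sr)$, so by \eqref{W} both $1/r$ and $|f'(\psi)\nabla\psi|$ are bounded by $Cr(1+W)/s$. We apply the divergence theorem in $\DD'$ and use the Young inequality. Since $\xi>\delta$ in $S_0$, we arrive at
\begin{equation}\label{flux}
s\le C\nu\int_{S_0}\Bigl(\frac{|\nabla\xi|^2}{\delta^2}+\frac{r^2(1+W)^2}{s^2}\Bigr)dx\le\frac{C\nu}{\delta^2}\int_{S_0}|\nabla\xi|^2\,dx+\frac{C\nu J}{\delta s^2}.
\end{equation}

\smallskip\noindent
\emph{Step 3: the gradient of $\xi$ in $S_0$.} Let $M\in C^{1,1}(\R)$ be the function which vanishes on $(-\infty,k]$ and satisfies $M''=\mathbf 1_{(k,k+\delta)}$. Then $0\le M(t)\le\delta t$ for $t>k$. By \eqref{zetaeq},
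\[
\Bigl(\Delta+\frac2r\partial_r\Bigr)M(\xi)-\frac1\nu\,\ue\cdot\nabla M(\xi)=M''(\xi)|\nabla\xi|^2\qquad\text{a.e. in }\DD.
\]
Let $g\ge0$ be a smooth even function which is supported in $\{s/4<|t|<2s\}$, equals $1$ on $[s/2,s]$, and satisfies $|g'|\le C/s$ and $|g''|\le C/s^2$. We multiply the last equation by $g(\psi)$ and integrate. The convective term drops out, since the field $g(\psi)\ue$ is solenoidal. Using $\dv(\ee_r/r)=0$ and \eqref{psieq}, we find
\begin{align*}
\int_{S_0}|\nabla\xi|^2\,dx&\le\int_\Omega M(\xi)\Bigl(\Delta-\frac2r\partial_r\Bigr)g(\psi)\,dx\\
&=\int_SM(\xi)\bigl(g''(\psi)|\nabla\psi|^2-g'(\psi)\,r^2\zeta\bigr)\,dx\le C\delta\Bigl(\frac J{s^2}+\frac Ds\Bigr).
\end{align*}
Together with \eqref{flux}, this gives
\begin{equation}\label{delta}
\delta s^3\le C\nu\,(J+sD).
\end{equation}

\smallskip\noindent
\emph{Step 4: the estimate of $J$.} In $S$ we have $\xi>\delta$ and $r\xi=|\omega|$, and also $r\le CD$ by Lemma~\ref{stream}. Since $(1+W)^2\le4+4W^3$,
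\[
J\le\frac4\delta\,\|\omega\|_2^2+CD\,\|\omega\|_2\,\|W\|_6^3\le C\Bigl(\frac D\delta+D^3\Bigr).
\]
Thus \eqref{delta} implies $\delta\le C\nu s^{-3}(D/\delta+D^3)$, and therefore
\[
\delta\le C\Bigl(\frac{\nu D}{s^3}\Bigr)^{1/2}+C\,\frac{\nu D^3}{s^3}.
\]
The assumption $\nu D^5\le s^3$ says precisely that $\nu D^3s^{-3}\le(\nu Ds^{-3})^{1/2}$. The lemma follows.
\end{proof}

\subsection{Obtaining a contradiction}

\begin{lemma}\label{final}
If \eqref{contra} holds, then $I\le C\eta^{1/4}I$.
\end{lemma}

\begin{proof}
Let $A_1,A_2,\dots$ be the connected components of $\{|\psi|>s\}$, and put $F=\psi-T$. This function vanishes outside $\bigcup_jA_j$. In $A_j$ we have $F=\psi\mp s$, so that
\begin{equation}\label{divF}
|\dv(F\X)|\le|\dv(\psi\X)|+4s\rho^{-7}.
\end{equation}
Since $F=0$ on $\partial A_j$, the field $\mathbf 1_{A_j}F\X$ is locally Lipschitz in $\R^3$. By \eqref{crude} it is $O(\rho^{-4})$ at infinity. Hence
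\[
\int_{A_j}\dv(F\X)\,dx=0\qquad\text{for every }j.
\]
Let $\zeta_j$ be the value of $\zeta$ at some point of $A_j$. Lemma~\ref{identity} can now be written as
\begin{equation}\label{split}
-7I=\sum_j\int_{A_j}(\zeta-\zeta_j)\,\dv(F\X)\,dx+\int_\Omega\zeta\,\dv(T\X)\,dx.
\end{equation}

We estimate the two terms on the right by means of \eqref{param} and of the inequality $D^{-2}\le CI^{1/2}$ from Lemma~\ref{lower}. By Lemma~\ref{PB}, \eqref{divF} and \eqref{Ilow}, the absolute value of the sum is at most
\[
C\Bigl(\frac{\nu D}{s^3}\Bigr)^{1/2}\bigl((I\log D)^{1/2}+s\bigr)\le C\Bigl(\frac{\nu D^5}{s^3}\log D\Bigr)^{1/2}D^{-2}I^{1/2}\le C\eta^{1/2}I.
\]
By Lemma~\ref{band}, the absolute value of the last integral in \eqref{split} is at most
\[
CD^{-4}\Bigl(D^{19}s^2\log\frac Ds\Bigr)^{1/4}\le C\eta^{1/4}I.
\]
Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
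We know that $0<I<\infty$. Fix $\eta$ so small that $C\eta^{1/4}<1$, where $C$ is the absolute constant of Lemma~\ref{final}. Then \eqref{contra} is impossible, and so $\nu D^{34}>\eta^4$. This is \eqref{goal}, which is equivalent to \eqref{bound}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{convex}]
This time we normalize so that $U=b=1$. Let $R$ be the largest distance from a point of $K$ to the axis, and let $\ell$ be the length of the projection of $K$ onto the axis. By convexity and symmetry, $K$ contains this projection and a horizontal disk of radius $R$. Hence it contains their convex hull, which is a double cone or a cone.

The inequality \eqref{trace} does not depend on the normalization of $a$. We apply it to the plane of the disk and to a plane through the axis. Since $|\ve|=1$ in $K$, it gives
\[
R^2\le CD^2,\qquad R\ell\le CD^2.
\]
Comparing volumes, we also have $\pi R^2\ell\ge1$. Therefore $\ell\ge cD^{-2}$ and $R\ge cD^{-2}$, and $K$ contains a ball centred on the axis of radius $a\ge c\min\{R,\ell\}\ge cD^{-2}$. Theorem~\ref{main} and \eqref{energy} now yield
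\[
\nu D^{34}\ge c\,a^{35}\ge cD^{-70}.
\]
Thus $\F=\nu D\ge c\,\nu\cdot\nu^{-1/104}$, as required.
\end{proof}

\end{document}
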